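\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\bA}{\mathbf A}
\newcommand{\bG}{\mathbf G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ws}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}

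\title{Unlikely intersections above a hybrid orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
The mixed hybrid conjecture of Richard and Yafaev describes the subvarieties of the universal abelian scheme in which a mixed hybrid orbit is dense. They reduced it to its Mordellic part, and Richard has since proved it over~$\Qb$.

We replace the points of the orbit by all cosets of dimension at most~$b$ through them. We prove that a complex subvariety on which these cosets cut out a dense set has codimension at most~$2b$ in a weakly special subvariety meeting the orbit. No non-degeneracy is assumed. The case~$b=0$ is the mixed hybrid conjecture over~$\C$.

The Zilber--Pink conjecture predicts the bound~$b$. We obtain it when the generic fibre is simple, when the subvariety is fibrewise non-degenerate, and for cosets of subgroups stable under all endomorphisms. The main tool is a Vojta inequality, for points of different abelian varieties, whose constants do not depend on the homomorphisms between them.
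\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix~$g\geq1$. We write~$\bA_g$ for the moduli space of complex principally polarised abelian varieties of dimension~$g$ with symplectic level~$3$ structure, $\pi:\cA_g\to\bA_g$ for the universal family, and~$A_s$ for the fibre at~$s$. The choice of level is immaterial, since our statements pass through finite covers.

Richard and Yafaev~\cite{RY} attach to a pointed abelian variety a subset of~$\cA_g$, its mixed hybrid orbit. They conjecture that an irreducible subvariety in which this orbit is dense is weakly special. This contains the Andr\'e--Oort and Andr\'e--Pink--Zannier conjectures for~$\bA_g$, and the Mordell--Lang conjecture. Their main theorem~\cite[Theorem~1.5]{RY} reduces the conjecture to its ``Mordellic part'', which Richard~\cite{Ri} has recently proved for subvarieties defined over~$\Qb$.

The conjecture is the case of subgroups of dimension zero in a Zilber--Pink problem. In this article we treat subgroups of every dimension, and arbitrary subvarieties over~$\C$.

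\subsection{Main statements}
Let~$A$ be a complex abelian variety and~$P\in A(\C)$.

\begin{definition}
The \emph{hybrid orbit}~$\Sigma(A)$ is the set of~$s\in\bA_g$ such that each simple factor of~$A_s$ has CM or is isogenous to a factor of~$A$. For an abelian variety~$A'$ put
\[
\Xi_{A'}=\{Q\in A'\mid dQ=\phi(P)\text{ for some }d\geq1,\ \phi\in\Hom(A,A')\}.
\]
For~$b\geq0$ put
\[
H_b(A,P)=\bigcup_{s\in\Sigma(A)}\ \bigcup_{\dim B\leq b}(\Xi_{A_s}+B),
\]
where~$B$ runs through the abelian subvarieties of~$A_s$.

A weakly special subvariety of~$\cA_g$ is \emph{$P$-special} if it meets some~$\Xi_{A_s}$. For an irreducible subvariety~$V\subseteq\cA_g$, we denote by~$\delta_P(V)$ the least codimension of~$V$ in a $P$-special subvariety containing it.
\end{definition}

The set~$H_0(A,P)$ is the mixed hybrid orbit of~\cite{RY}. Weakly special subvarieties are recalled in~\S\ref{sec:ws}. We shall see there that a $P$-special subvariety~$T$ meets~$\Xi_{A_s}$ for every~$s\in\pi(T)$.

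Applied to~$V\times\{(A,P)\}$, the Zilber--Pink conjecture predicts the following.

\begin{conjecture}\label{conj}
Let~$V\subseteq\cA_g$ be irreducible. If~$V\cap H_b(A,P)$ is Zariski dense in~$V$, then~$\delta_P(V)\leq b$.
\end{conjecture}

\subsubsection{Results}
For an abelian subvariety~$B\leq A_s$, let~$w(B)$ be the largest dimension of the image of a homomorphism~$B\times B\to A_s$. Then~$w(B)$ increases with~$B$, and~$w(B)\leq2\dim B$. The difference~$w(B)-\dim B$ is the dimension of the largest common isogeny factor of~$B$ and~$A_s/B$.

\begin{theorem}\label{thm:main}
Let~$V\subseteq\cA_g$ be an irreducible subvariety over~$\C$. If $V\cap H_b(A,P)$ is Zariski dense in~$V$, then
\[
\delta_P(V)\leq 2b.
\]
More precisely, $\delta_P(V)\leq m$ as soon as the sets~$V\cap(\Xi_{A_s}+B)$, for~$s\in\Sigma(A)$ and~$w(B)\leq m$, have Zariski dense union in~$V$.
\end{theorem}

If~$B$ is stable under~$\End(A_s)$, then~$w(B)=\dim B$. For such subgroups we therefore get the conjectured bound, for every~$V$. This covers all subgroups of those fibres which have no repeated simple factor. We also get the conjectured bound for arbitrary subgroups, under a hypothesis on~$V$.

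\begin{theorem}\label{thm:sharp}
Conjecture~\ref{conj} holds in each of the following cases.
\begin{enumerate}
\item\label{it:simple} The geometric generic fibre of~$\cA_g$ over~$\pi(V)$ is simple.
\item\label{it:nd} The positive dimensional irreducible subvarieties of the fibres~$V\cap A_s$ which have codimension at most~$b$ in a coset do not have Zariski dense union in~$V$.
\end{enumerate}
\end{theorem}

For instance, suppose that~$V$ lies in no proper weakly special subvariety of~$\cA_g$. Then~\eqref{it:simple} applies, and~$V\cap H_b(A,P)$ is not dense in~$V$ for any~$b<\codim V$.

The case~$b=0$ of Theorem~\ref{thm:main} is~\cite[Conjecture~1.4]{RY}.

\begin{corollary}\label{cor}
If~$V\cap H_0(A,P)$ is Zariski dense in~$V$, then~$\pi(V)$ is weakly special. Over a finite cover of~$\pi(V)$, the variety~$V$ lifts to a variety~$V'$ with~$d\cdot V'=\phi(P)+\mathcal B$, where~$d\geq1$, where~$\mathcal B$ is an abelian subscheme, and where~$\phi$ is a homomorphism from the constant abelian scheme~$A$. If~$V$ contains a torsion point, one can take~$\phi=0$.
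\end{corollary}

The proofs use neither~\cite{RY} nor~\cite{Ri}, nor the hybrid conjecture for~$\bA_g$ proved in~\cite{RY2}.

\subsubsection{Earlier work}
For~$b=0$, the articles~\cite{RY,Ri} were preceded by work of Gao~\cite{Ga1} and Dill~\cite{Di1,Di3} on isogeny orbits. For~$b>0$, curves were studied by Dill~\cite{Di1} above isogeny orbits and by Ferrigno~\cite{Fe} above CM points. Barroero, Capuano, Ge and Tropeano~\cite{BCGT} treat subvarieties of any dimension and all fibres, but only flat subgroup schemes, and outside a degeneracy locus.

When~$V$ lies in one fibre and is defined over~$\Qb$, results under hypothesis~\eqref{it:nd} go back to R\'emond~\cite{Re2} and Habegger--Pila~\cite{HP}. The recent preprint~\cite{OA} proves the Zilber--Pink conjecture for a fixed abelian variety over~$\Qb$, which gives the complex case by~\cite{BD}. Our results are thus new only when~$\dim\pi(V)>0$.

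\subsection{The remaining case}
We do not prove Conjecture~\ref{conj} in general. Here is a typical configuration lying between~$b$ and~$2b$. Let~$\cA\to S$ be an abelian scheme of relative dimension~$b$, let~$\sigma$ be a section, and let~$X\subseteq\cA$ be a proper subvariety dominating~$S$. For sufficiently general data, the conjecture says that the points~$(n\sigma(s),\sigma(s))$, with~$n\in\Z$ and~$s$ in a hybrid orbit, do not meet~$X\times_S\sigma(S)$ in a dense set.

The integer~$n$ can be too large for point counting. On the other hand, the height of~$\sigma(s)$ is bounded by a multiple of that of~$s$, which is too small for our Vojta inequality. In general each of these two methods accounts for a codimension of at most~$b$. This is the origin of the factor~$2$.

\subsection{Strategy}
We take a generic sequence in~$V$ and compare the N\'eron--Tate height of its points with the height of their images in~$\bA_g$.

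\subsubsection{Large heights}
We use the generalised Vojta inequality of R\'emond~\cite{Re1}, as extended by Ange and Dill~\cite{Di2}. The idea of applying it across fibres is Dill's~\cite{Di3}. It requires a lower bound for intersection numbers. Richard~\cite{Ri} obtained one for the Faltings--Vojta difference maps, using positivity and integrality of cycle classes. We need one for the quotient by an arbitrary subspace of the Lie algebra, and derive it from invariant theory and Liouville's inequality (Theorem~\ref{thm:liouville}). Tate's limiting argument then removes all dependence on the degrees of isogenies (Theorem~\ref{thm:vojta}).

For a fixed abelian variety, the separation of a sequence into height scales, the passage to quotients in~\S\ref{sec:large}, and the statement of Lemma~\ref{lem:ax} appear in~\cite{OA}. The use of real endomorphisms in such problems goes back to R\'emond (see~\cite{Re2}).

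\subsubsection{Small heights}
In~\S\ref{sec:small} we follow the Pila--Zannier strategy in the form given by Habegger--Pila~\cite{HP} and Daw--Ren~\cite{DR}, with Gao's Ax--Schanuel theorem~\cite{Ga2}.

\subsubsection{Combining the two cases}
In both cases we obtain a fibration of~$V$. We embed its base into~$\cA_g$ again, above another hybrid orbit (\S\ref{sec:ws}), and repeat until we reach a point. All the fibrations coming from large heights are then estimated by a single Vojta inequality. A preliminary fibration, in the manner of Barroero--Dill~\cite{BD}, reduces the problem from~$\C$ to~$\Qb$.

\section{Weakly special sets and contractions}\label{sec:ws}

The main result of this section is Proposition~\ref{prop:contract}. A sequence in an irreducible variety is \emph{generic} if each proper closed subset contains only finitely many of its terms. We often extract subsequences, and then assume that all the dimensions involved are constant.

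For~$x\in A'$ there is a smallest abelian subvariety~$B(x)\leq A'$ such that $x\in\Xi_{A'}+B(x)$. For every homomorphism~$q$ we have
\begin{equation}\label{eq:B}
B(q(x))=q(B(x)).
\end{equation}
This is proved in Lemma~\ref{lem:B}.

\subsection{Defects}
Let~$u:\cX_g=\R^{2g}\times\mathfrak H_g\to\cA_g$ be the uniformisation. Each~$\tau\in\mathfrak H_g$ defines a complex structure~$J_\tau$ on~$\R^{2g}$. Period matrices identify~$\cX_g$ with the open subset~$\C^g\times\mathfrak H_g$ of an affine space, in which we take Zariski closures.

We recall some facts from~\cite{Pi,Ga1,Ga2}. The weakly special subsets of~$\cX_g$ are the sets
\begin{equation}\label{eq:T}
T=(v_0+v_1+U_\R)\times\bG_1(\R)^+\tau .
\end{equation}
Here~$(\bG,\Omega)$ is a connected Shimura subdatum of~$(\mathrm{GSp}_{2g},\mathfrak H_g)$ and~$\tau\in\Omega$. The group~$\bG_1$ is a connected normal semisimple $\Q$-subgroup of~$\bG$, the subspace~$U\subseteq\Q^{2g}$ is $\bG$-stable, $v_0\in\Q^{2g}$, and~$v_1\in\R^{2g}$ is fixed by~$\bG_1$. These sets are also the irreducible bi-algebraic subsets of~$\cX_g$, and their images are the weakly special subvarieties. A non-empty intersection of weakly special subsets is weakly special.

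At a point of~$T$ above~$x\in A_s$, the space~$U$ defines an abelian subvariety~$G_T\leq A_s$, the \emph{direction} of~$T$. The $\bG_1$-invariants of~$\Z^{2g}$ define an abelian subvariety~$C\leq A_s$ which does not vary along~$T$, and~$v_1$ defines a point~$c\in C$. By~\eqref{eq:B} we have~$B(x)+G_T=B(c)+G_T$. So the condition
\[
B(x)\subseteq G_T
\]
holds at all points of~$T$ or at none. It says that~$x+G_T$ meets~$\Xi_{A_s}$. Thus it holds exactly when~$u(T)$ is $P$-special, and we then call~$T$ $P$-special. This property is preserved by non-empty intersections.

A \emph{branch} at~$x\in\cA_g$ is an irreducible component of the analytic germ at~$x$ of an algebraic subvariety. We view branches and cosets through~$x$ inside~$\cX_g$, by means of a lift of~$x$ which we change when convenient. A branch~$Y$ lies in a smallest weakly special subset~$\ws Y$, whose direction we denote by~$G_Y$, and in a smallest $P$-special subset~$\ws Y_P$. The numbers
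\[
\delta(Y)=\dim\ws Y-\dim Y,\qquad \delta_P(Y)=\dim\ws Y_P-\dim Y
\]
depend only on the Zariski closure of~$Y$. If~$Y$ lies in a fibre, then~$\ws Y=x+G_Y$ is the smallest coset containing it.

A branch~$Y\subseteq V$ is \emph{weakly optimal} in~$V$ if~$\delta(Y')>\delta(Y)$ for all branches $Y\subsetneq Y'\subseteq V$. Any branch in~$V$ can be enlarged to a weakly optimal one without increasing~$\delta$.

The formation of~$\delta(Y)$ and~$G_Y$ commutes with~$\mathrm{Aut}(\C/\Q(\zeta_3))$, branches being points of the normalisation. Indeed, the weakly special subvarieties are the components of the fibres of special subvarieties of~$\cA_g\times\cA_g$ over points of the second factor. Conjugates of special subvarieties are special, by~\cite{De}.

\subsection{Two theorems of Gao}
A \emph{fibration} consists of~$(\bG,\Omega)$, $\bG_1$, $U$, $v_0$ as in~\eqref{eq:T}, and of a $\bG$-stable subspace~$U'\subseteq\Q^{2g}$ which is orthogonal to~$U$ and fixed by~$\bG_1$. Write~$\Omega=\Omega_1\times\Omega_2$, where~$\bG_1(\R)^+$ is transitive on~$\Omega_1$ and acts trivially on~$\Omega_2$. The \emph{total space} is the special subset
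\[
\cD=(v_0+U_\R+U'_\R)\times\Omega .
\]
The \emph{leaves} are the sets~$(v_0+v_1+U_\R)\times\Omega_1\times\{\tau_2\}$, for~$v_1\in U'_\R$ and~$\tau_2\in\Omega_2$. This is the explicit form of a mixed Shimura subdatum together with the orbits of a normal subgroup whose reductive part is semisimple.

\begin{theorem}[{\cite[Theorems 1.1 and 1.4 of the arXiv version]{Ga2}}]\label{thm:gao}\leavevmode
\begin{enumerate}
\item\label{it:AS} Let~$\mathcal Z\subseteq\cX_g$ be an irreducible complex analytic germ and~$Y$ the Zariski closure of~$u(\mathcal Z)$. Then~$\delta(Y)\leq\dim\mathcal Z^{Zar}-\dim\mathcal Z$.
\item\label{it:fin} For every irreducible~$V\subseteq\cA_g$ there are finitely many fibrations with the following property. If~$Y$ is weakly optimal in~$V$, then~$\ws Y$ is, for a suitable lift, a leaf of one of them.
\end{enumerate}
\end{theorem}

Inside one fibre, \eqref{it:AS} is Ax's theorem~\cite{Ax}. It follows from~\eqref{it:fin} that the directions~$G_Y$ of the weakly optimal branches of~$V$ have bounded degree.

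\subsection{Contractions}
Given a fibration, choose a CM point~$\tau_1^0\in\Omega_1$. Let~$q$ be a positive integer multiple of the orthogonal projector onto~$U'$ which preserves~$\Z^{2g}$. The fibres of the map
\[
\rho:\cD\to\cX_g,\qquad (v,\tau_1,\tau_2)\mapsto(qv,\tau_1^0,\tau_2)
\]
are the leaves. If~$x\in A_s$ has a lift~$\tilde x\in\cD$, we put~$x^\flat=u(\rho(\tilde x))$ and~$s^\flat=\pi(x^\flat)$. The complex structure on~$U'_\R$ does not depend on~$\tau_1$. So~$q$ is a homomorphism~$A_s\to A_{s^\flat}$, it kills the direction of the leaf, and~$x^\flat=q(x)$.

This construction is algebraic. For small enough congruence groups, the variety $\Gamma_1\backslash\Omega_1\times\Gamma_2\backslash\Omega_2$ has two morphisms~$s$ and~$s^\flat$ to~$\bA_g$. Both are defined over~$\Qb$, as they preserve CM points, and~$q$ is a homomorphism between the two pulled back abelian schemes. In the first of these, the image of~$\cD$ is a torsion translate~$\mathcal E$ of an abelian subscheme. Thus~$u$ induces a finite unramified morphism~$\iota:\mathcal E\to\cA_g$, and~$u\circ\rho$ induces a morphism~$\mathcal E\to\cA_g$. Both are defined over~$\Qb$.

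By bi-algebraicity, the image under~$\rho$ of a weakly special~$T\subseteq\cD$ is weakly special, and so is every non-empty preimage of a weakly special subset. The same holds for $P$-special subsets, by~\eqref{eq:B} and because~$\cD$ is $P$-special. By homogeneity, $T\to\rho(T)$ is a submersion.

\begin{proposition}\label{prop:contract}
Let~$x_n$ be a generic sequence in~$V$, with lifts in the total space of a fibration, and let~$F_n$ be the leaf through~$x_n$. After extraction, the following hold.
\begin{enumerate}
\item The sequence~$x_n^\flat$ is generic in an irreducible subvariety~$V^\flat\subseteq\cA_g$, and~$\rho$ induces a submersion of smooth germs~$(V,x_n)\to(V^\flat,x_n^\flat)$.
\item For these germs, $\rho(\ws V_P)=\ws{V^\flat}_P$ and
\begin{equation}\label{eq:drop}
\delta_P(V)-\delta_P(V^\flat)=\dim(\ws V_P\cap F_n)-\dim_{x_n}(V\cap F_n).
\end{equation}
\item If all~$\pi(x_n)$ lie in~$\Sigma(A)$, then all~$\pi(x_n^\flat)$ lie in~$\Sigma(A\times A^+)$ for some abelian variety~$A^+$.
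\end{enumerate}
\end{proposition}

We call~$(V^\flat,x_n^\flat)$ the \emph{contraction} of~$(V,x_n)$. Note that replacing~$(A,P)$ by~$(A\times A^+,(P,0))$ changes none of the groups~$\Xi_{A'}$.

\begin{proof}
After extraction, the images of the lifts in~$\mathcal E$ form a generic sequence in an irreducible subvariety~$V'$, and~$\iota(V')=V$. Let~$V^\flat$ be the closure of the image of~$V'$ under the second morphism. For large~$n$, the three varieties are smooth at the $n$-th point, $V'\to V$ is \'etale there, and~$V'\to V^\flat$ is smooth there. This gives~(1). The equality~$\rho(\ws V_P)=\ws{V^\flat}_P$ follows from the stability of $P$-special subsets under image and preimage. Comparing the fibre dimensions of the two submersions gives~\eqref{eq:drop}. Assertion~(3) is Lemma~\ref{lem:hybrid}.
\end{proof}

\section{A Vojta inequality across fibres}\label{sec:vojta}

In this section and the next two, the given varieties and points, including~$A$ and~$P$, are defined over~$\Qb\subseteq\C$. The main result of this section is Theorem~\ref{thm:vojta}.

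\subsection{Heights and real homomorphisms}
Let~$h(s)\geq1$ be a Weil height on~$\bA_g$ attached to a projective embedding. Let~$\mathcal L$ be a symmetric rigidified line bundle on~$\cA_g$ inducing four times the principal polarisation. We write~$|x|^2$ for the associated N\'eron--Tate height.

Choose a basis of~$\pi_*\mathcal L$ on each member of a finite affine cover of~$\bA_g$, and assign each~$s$ to a member containing it. This gives projectively normal embeddings~$A_s\subseteq\mathbb P^N$. We thus have a height~$h(x)$ for points of~$A_s$, and a degree and a height~$h(X)\geq0$ for subvarieties, normalised as in~\cite{Di2}.

Duplication on~$A_s$ is given by a tuple~$\Phi_s$ of quartic forms whose coefficients are regular in~$s$. For a tuple of polynomials, let~$\|\cdot\|_v$ be the largest of their $\ell^1$ norms if~$v$ is archimedean, and the largest of their Gauss norms otherwise. Let~$h_1$ be the resulting height. There is~$c_0\geq1$ such that
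\begin{equation}\label{eq:c0}
h_1(\Phi_s)\leq c_0h(s),\qquad \bigl|h(x)-|x|^2\bigr|\leq c_0h(s)\quad(x\in A_s).
\end{equation}
The second estimate is due to Silverman and Tate; see~\cite[Theorem~A.1]{DGH}.

A \emph{real homomorphism} of polarised abelian varieties is an element~$f$ of $\Hom(A',A'')\otimes\R$. It acts faithfully on the Hermitian Lie algebras, with operator norm~$\|f\|$, and it acts on the normed space~$A'(\Qb)\otimes\R$. We have $|f(x)|\leq\|f\|\,|x|$, because a nef class has non-negative canonical height. The adjoint~$f^\dagger$ is a real homomorphism. So are the spectral projectors of~$ff^\dagger$, being polynomials in~$ff^\dagger$. We write~$p_G$ for the orthogonal projector onto an abelian subvariety~$G$. The distance between two subspaces is the norm of the difference of their orthogonal projectors.

\begin{theorem}\label{thm:vojta}
Given~$g$, $r\geq2$, $\Delta\geq1$ and~$\eps>0$, there is~$c\geq1$ with the following property. For~$1\leq j\leq r$, let~$X_j\subseteq A_{s_j}$ be irreducible of degree at most~$\Delta$, and let~$x_j\in X_j$. Assume
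\[
|x_j|^2\geq c\,(h(s_j)+h(X_j)),\qquad |x_{j+1}|\geq c\,|x_j|\quad(j<r).
\]
Put~$\hat x=(x_j/|x_j|)_j$. Let~$e$ be a real endomorphism of~$\prod_jA_{s_j}$ which is an orthogonal projector and satisfies~$|\hat x-e(\hat x)|\leq1/c$.

Then there are irreducible subvarieties~$Y_j$ with~$x_j\in Y_j\subseteq X_j$, and a complex subspace~$R\subseteq\bigoplus_j\Lie A_{s_j}$ at distance less than~$\eps$ from the image of~$e$, such that
\begin{equation}\label{eq:deg}
\dim\Bigl(R\cap\bigoplus_j\Lie G_{Y_j}\Bigr)>\sum_j\delta(Y_j).
\end{equation}
\end{theorem}

\subsection{Preliminaries}
The following is~\cite[Theorem~1.1]{Di2}, in the case where~$\mathcal X$ is the product itself, $\mathcal P=\cN^{3}$, $t_1=3$ and~$t_2=4$.

\begin{theorem}[R\'emond, Ange, Dill]\label{thm:dill}
Given integers~$r\geq2$ and~$N,\Delta,M,\theta,\omega\geq1$, there is~$c_1\geq1$ with the following property. Let~$X_j\subseteq\mathbb P^N$ be irreducible, of positive dimension and of degree at most~$\Delta$, and let~$x\in X=\prod_{j=1}^rX_j$. Let~$a_j\geq1$ be integers with~$a_j\geq c_1a_{j+1}$, and let~$\beta_j\geq1$. Put~$\cN=\mathcal O(a_1,\dots,a_r)$, and let~$\cM$ be a nef line bundle on~$X$. Assume:
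\begin{enumerate}
\item[(i)] The bundle~$\cN^3\otimes\cM^{-1}$ is generated by sections~$Z=(Z_1,\dots,Z_M)$. For some section~$\sigma$ of~$\cN\otimes\cM$ with~$\sigma(x)\neq0$, the~$\sigma Z_i$ are given by polynomials of multidegree~$4a$, whose family of coefficients has projective height at most~$\sum a_j\beta_j$.
\item[(ii)] For each product~$Y=\prod Y_j$ of irreducible varieties with~$x\in Y\subseteq X$,
\[
(\cM^{\dim Y}\cdot Y)\geq\theta^{-1}\prod_j(\deg Y_j)^{-\omega}a_j^{\dim Y_j}.
\]
\item[(iii)] For each~$j$ we have~$h(x_j)\geq c_1(h(X_j)+\beta_j)$.
\end{enumerate}
Then~$\sum a_jh(x_j)\leq c_1\bigl(3\sum a_jh(x_j)-h(Z(x))\bigr)$.
\end{theorem}

For a complex subspace~$R\subseteq\bigoplus_j\Lie A_{s_j}$, let~$\eta_R$ be the pull-back of the invariant curvature form of~$\boxtimes_j\mathcal L$ by the orthogonal projector with kernel~$R$. For a product~$Y$ of irreducible subvarieties, put
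\[
I_Y(R)=\int_Y\eta_R^{\dim Y}\geq0.
\]
This vanishes exactly when~$T_yY\cap R\neq0$ at every smooth point~$y$ of~$Y$.

\begin{lemma}[cf.~\cite{OA}]\label{lem:ax}
Let~$x\in Y'=\prod Y'_j$, and suppose~$I_{Y'}(R)=0$. Then~\eqref{eq:deg} holds for some irreducible~$Y_j$ with~$x_j\in Y_j\subseteq Y'_j$.
\end{lemma}

\begin{proof}
There are countably many abelian subvarieties~$G\leq\prod A_{s_j}$. So we can choose a smooth point~$y\in Y'$ at which~$\dim(T_yY'\cap R)$ and all the $\dim(T_yY'\cap\Lie G)$ take their generic values. By the constant rank theorem, $Y'\cap(y+\exp R)$ contains a germ of analytic curve through~$y$. Let~$Z$ be its Zariski closure, $G=G_Z$ and~$L=T_yY'+\Lie G$. By Ax's theorem,
\[
\dim L-\dim Y'\leq\dim G-\dim Z<\dim(R\cap\Lie G).
\]
The projection of~$Y'$ modulo~$G$ has constant rank near~$y$ and is constant on~$Z$. Hence~$T_zY'\subseteq L$ for~$z\in Z$ near~$y$. As~$Y'$ is a product, each component of a vector in~$T_zZ$ lies in~$T_zY'$, hence in~$L$. The spaces~$T_zZ$, for smooth points~$z$ of~$Z$ near~$y$, span~$\Lie G$. So~$\Lie H\subseteq L$, where~$H=\prod H_j$ and~$H_j$ is the $j$-th projection of~$G$. Therefore
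\[
\sum_j\Bigl(\dim H_j-\dim_{y_j}\bigl(Y_j'\cap(y_j+H_j)\bigr)\Bigr)=\dim L-\dim Y'<\dim(R\cap\Lie H).
\]
By semicontinuity of fibre dimension, the inequality between the outer terms also holds with~$x$ in place of~$y$. Let~$Y_j$ be a component of~$Y'_j\cap(x_j+H_j)$ through~$x_j$ of largest dimension. Replacing~$H_j$ by~$G_{Y_j}$ lowers the left side by~$\sum\dim(H_j/G_{Y_j})$, and the right side by at most this amount.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vojta}}
We may take~$\eps<1$ rational. For large~$c$, the~$X_j$ have positive dimension by~\eqref{eq:c0}. Suppose that the conclusion fails. Let~$R_0$ be the image of~$e$, let~$p=1-e$, and let~$L$ be the class of~$\boxtimes_j\mathcal L$. By Lemma~\ref{lem:ax}, we have~$I_Y(R)>0$ for each product~$Y$ with~$x\in Y\subseteq\prod X_j$ and each~$R$ at distance less than~$\eps$ from~$R_0$. Theorem~\ref{thm:liouville} gives
\begin{equation}\label{eq:I}
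I_Y(R_0)\geq\theta^{-1}\prod_j(\deg Y_j)^{-\omega},
\end{equation}
where~$\theta$ and~$\omega$ depend only on~$g,r,\eps$. Let~$c_1$ be given by Theorem~\ref{thm:dill} with~$M=gr+1$. Choose a rational N\'eron--Severi class~$\alpha$ on~$\prod A_{s_j}$ such that, as Hermitian forms,
\[
p^*L\leq\alpha\leq p^*L+L/(4c_1).
\]
Let~$n=(n_1,\dots,n_r)$ be positive integers with~$n_j\geq c_1n_{j+1}$, viewed as a diagonal endomorphism. We claim that, if~$c$ is large in terms of~$c_0$ and~$c_1$, then
\begin{equation}\label{eq:claim}
|nx|^2\leq4c_1\,|p(nx)|^2 .
\end{equation}
By homogeneity and continuity, \eqref{eq:claim} then holds for~$n_j=1/|x_j|$. This gives $r\leq4c_1/c^2$, which is false for large~$c$ and proves the theorem.

\begin{proof}[Proof of the claim]
Multiplying~$n$ by an integer, we may assume that~$n^*\alpha$ is the class of a symmetric line bundle~$\cM_0$. With~$\cN_0=\mathcal O(n_1^2,\dots,n_r^2)$, we may also assume that the ample bundles~$\cN_0^3\otimes\cM_0^{-1}$ and~$\cN_0\otimes\cM_0$ on~$\prod A_{s_j}$ are globally generated. Choose~$M$ generating sections~$\zeta_i$ of the first, and finitely many generating sections~$\sigma_l$ of the second. By projective normality, $\sigma_l\zeta_i$ is given by a polynomial~$Q_{li}$ of multidegree~$(4n_j^2)_j$.

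We have no control over these data, but we can make them negligible. Let~$k\to\infty$ with everything else fixed, and put
\[
a_j=4^kn_j^2,\qquad\cM=[2^k]^*\cM_0,\qquad Z_i=[2^k]^*\zeta_i,\qquad\sigma=[2^k]^*\sigma_l,
\]
where~$l$ is chosen so that~$\sigma_l(2^kx)\neq0$. The section~$\sigma Z_i$ is obtained by substituting the $k$-th iterates of the~$\Phi_{s_j}$ into~$Q_{li}$. We have $\|\Phi^{\circ k}\|_v\leq\|\Phi\|_v^{(4^k-1)/3}$ at every place. So the resulting family of polynomials has height at most
\[
\tfrac43c_0\sum_ja_jh(s_j)+O(1).
\]
Hence~(i) holds for large~$k$, with~$\beta_j=2c_0h(s_j)$. Multiplication by an integer~$m$ acts on~$H_{2d}$ by~$m^{2d}$, so
\[
(\cM^{\dim Y}\cdot Y)=(\alpha^{\dim Y}\cdot Y)\prod_ja_j^{\dim Y_j}\geq I_Y(R_0)\prod_ja_j^{\dim Y_j}.
\]
Thus~(ii) follows from~\eqref{eq:I}. Condition~(iii) follows from~\eqref{eq:c0} when~$c$ is large.

Finally, $h(Z(x))=h(\zeta(2^kx))=4^k\bigl(3|nx|^2-\hat h_\alpha(nx)\bigr)+O(1)$. We apply Theorem~\ref{thm:dill}, divide by~$4^k$ and pass to the limit. With~$E=\sum n_j^2(h(x_j)-|x_j|^2)$, we get
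\[
|nx|^2+E\leq c_1\bigl(\hat h_\alpha(nx)+3E\bigr)\leq c_1|p(nx)|^2+\tfrac14|nx|^2+3c_1E.
\]
By~\eqref{eq:c0} we have~$|E|\leq(c_0/c)|nx|^2$. So~\eqref{eq:claim} holds once~$c\geq2c_0(3c_1+1)$.
\end{proof}

\section{Points of large height}\label{sec:large}

A sequence~$x_n\in A_{s_n}$ is \emph{large} if~$h(s_n)=o(|x_n|^2)$, and \emph{small} if~$|x_n|^2=O(h(s_n))$. The main result of this section is Theorem~\ref{thm:large}. It does not require~$s_n\in\Sigma(A)$.

\begin{lemma}\label{lem:vertical}
Let~$x_n$ be generic in~$V$, and let~$G_n\leq A_{s_n}$ have bounded degree. After extraction, there is a fibration with leaves~$x_n+G_n$, for which~$s_n^\flat=s_n$ and~$q$ is a fixed multiple of~$1-p_{G_n}$. There is a unique component~$X_n$ of $V\cap(x_n+G_n)$ through~$x_n$. It has bounded degree, and
\[
h(X_n)\ll h(s_n)+|(1-p_{G_n})x_n|^2.
\]
\end{lemma}

\begin{proof}
The lattices~$\Lambda=H_1(G_n,\Z)$ and~$\Lambda^\perp$ have finitely many symplectic types, and~$\Lambda\oplus\Lambda^\perp$ has bounded index in~$\Z^{2g}$. So the~$\Lambda$ form finitely many orbits under the level~$3$ congruence group. After extraction and a choice of lifts, $U=\Lambda\otimes\Q$ is constant. Take for~$\bG$ the stabiliser of~$U$, and take~$\bG_1=1$, $U'=U^\perp$ and~$v_0=0$.

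By Proposition~\ref{prop:contract}, the germ of~$V\cap(x_n+G_n)$ at~$x_n$ is smooth. Its closure~$X_n$ is a component of the member at~$x_n^\flat$ of a fixed algebraic family of subvarieties of~$\mathbb P^N$. This member is defined by equations of bounded degree and of height~$\ll h(s_n)+|x_n^\flat|^2$. We conclude by the geometric and arithmetic B\'ezout theorems.
\end{proof}

Let~$x_n$ be large. Consider sequences~$G_n\leq A_{s_n}$, of bounded degree and constant dimension, such that
\[
|(1-p_{G_n})x_n|=o(|x_n|).
\]
We call one of them \emph{dominant} if no subsequence of~$x_n$ admits such a sequence of smaller dimension. A dominant sequence exists after extraction, since~$G_n=A_{s_n}$ satisfies the estimate. The corresponding~$X_n$ have height~$o(|x_n|^2)$. In particular, they have positive dimension for large~$n$.

\begin{theorem}\label{thm:large}
For~$1\leq j\leq r$, let~$x_{j,n}$ be a large generic sequence in~$V_j\subseteq\cA_g$, and assume~$|x_{j+1,n}|=o(|x_{j,n}|)$ for~$j<r$. Let~$G_{j,n}$ be dominant, and let~$X_{j,n}$ be as in Lemma~\ref{lem:vertical}. Put~$x_n=(x_{j,n})_j$, and let~$p_n$ be the orthogonal projector onto~$\prod_jG_{j,n}$. Then, after extraction,
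\[
G_{X_{j,n}}=G_{j,n}\ \text{ for all }j,\qquad\sum_j\delta(X_{j,n})\leq\dim p_n(B(x_n)).
\]
\end{theorem}

\subsection{Removing the point~\texorpdfstring{$P$}{P}}
We identify each~$\Lie A_{s_{j,n}}$ isometrically with~$\C^g$. This gives a meaning to limits of subspaces and of real homomorphisms. Put~$\hat x_n=(x_{j,n}/|x_{j,n}|)_j$. We say that a subspace~$W\subseteq\C^{gr}$ \emph{carries} the sequence~$x_n$ if
\begin{equation}\label{eq:carry}
\hat x_n=\phi_n(P)+f_n(y_n)+o(1),
\end{equation}
where the~$\phi_n$ are real homomorphisms from~$A$ of bounded norm, the~$|y_n|$ are bounded, and the~$f_n$ are real homomorphisms whose matrices in unitary bases converge to a linear map with image~$W$.

\begin{proposition}\label{prop:carry}
Let~$x_{j,n}$ be large sequences with~$|x_{j+1,n}|=o(|x_{j,n}|)$. Let $X_{j,n}\subseteq A_{s_{j,n}}$ be irreducible subvarieties through~$x_{j,n}$, of bounded degree and of height~$o(|x_{j,n}|^2)$. Suppose that~$W$ carries~$x_n$.

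After extraction, there are irreducible~$Y_{j,n}$ with~$x_{j,n}\in Y_{j,n}\subseteq X_{j,n}$, not all of dimension zero, such that~$\bigoplus_j\Lie G_{Y_{j,n}}$ has a limit~$H$ and
\begin{equation}\label{eq:adm}
\dim(W\cap H)\geq\sum_j\delta(Y_{j,n}).
\end{equation}
\end{proposition}

\begin{proof}
We may assume that~$\phi_n$ converges. Let~$E$ be the image of its limit, and let~$m=gr+1$. Choose indices~$n=n_1<n_2<\dots<n_m$, depending on~$n$, such that~$|x_{1,n_i}|=o(|x_{r,n_{i+1}}|)$. By~\eqref{eq:carry},
\[
(\hat x_{n_1},\dots,\hat x_{n_m})=F_n(P,y_{n_1},\dots,y_{n_m})+o(1),
\]
where the real homomorphisms~$F_n$ converge to a map with image
\[
R=\{(v+w_1,\dots,v+w_m)\mid v\in E,\ w_i\in W\}.
\]
Let~$e_n$ be the spectral projector of~$F_nF_n^\dagger$ for the eigenvalues which do not tend to zero. Its image tends to~$R$, and~$\|(1-e_n)F_n\|\to0$.

After reordering the~$rm$ points, Theorem~\ref{thm:vojta} applies for each fixed~$\eps$ and all large~$n$. Let~$\eps$ tend to zero slowly. We obtain subvarieties~$Y_{i,j,n}\subseteq X_{j,n_i}$ through~$x_{j,n_i}$. After extraction, $\bigoplus_j\Lie G_{Y_{i,j,n}}$ has a limit~$H_i$, and $\delta_i=\sum_j\delta(Y_{i,j,n})$ is constant. Passing to the limit in~\eqref{eq:deg} gives
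\[
\dim\Bigl(R\cap\bigoplus_iH_i\Bigr)>\sum_i\delta_i .
\]
The space on the left contains~$\bigoplus_i(W\cap H_i)$ with codimension at most~$\dim E<m$, and the two are equal if some~$H_i$ is zero. If some~$H_i$ is zero, it follows that~$\dim(W\cap H_{i'})>\delta_{i'}$ for some~$i'$. If none is zero, it follows that $\dim(W\cap H_{i'})\geq\delta_{i'}$ for some~$i'$. In both cases~$H_{i'}\neq0$, and the indices~$n_{i'}$ give the required subsequence.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:large}}
We first find a subspace carrying~$x_n$. Let~$\lambda_n$ be the diagonal real endomorphism~$(1/|x_{j,n}|)_j$, and put~$y_n=\lambda_np_nx_n$. Then~$\hat x_n=y_n+o(1)$. Let~$e_n$ be the orthogonal projector onto~$\lambda_np_n\Lie B(x_n)$. It is a real endomorphism. Since~$x_n\in\Xi+B(x_n)$, we can write
\[
(1-e_n)y_n=\phi_n(P)
\]
for a real homomorphism~$\phi_n$.

Let~$A_P$ be the neutral component of the Zariski closure of~$\Z P$. We may assume that~$\phi_n$ factors through the orthogonal projector onto~$A_P$. Then $\psi_n=(\phi_n^\dagger\phi_n)^{1/2}$ lies in~$\End(A_P)\otimes\R$, and we have $\|\psi_n\|=\|\phi_n\|$ and $|\psi_n(P)|=|\phi_n(P)|\leq\sqrt r$. The map~$\psi\mapsto|\psi(P)|$ is a norm on~$\End(A_P)\otimes\R$. So~$\phi_n$ is bounded. After extraction, the images of the~$e_n$ therefore converge to a subspace~$W$ which carries~$x_n$, and
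\[
\dim W=\dim p_n(B(x_n)),\qquad W\subseteq\mathfrak g:=\lim\bigoplus_j\Lie G_{j,n}.
\]

We now omit~$n$ from the notation. Consider tuples of irreducible~$Y_j$, with $x_j\in Y_j\subseteq X_j$, which satisfy~\eqref{eq:adm} along a subsequence. The tuple of points is one. Choose one with~$\sum\dim Y_j$ maximal, and pass to its subsequence. Enlarging~$Y_j$ without increasing~$\delta(Y_j)$ preserves~\eqref{eq:adm}. So each~$Y_j$ is weakly optimal in~$X_j$ for large~$n$.

We claim that~$G'_j:=G_{Y_j}$ has bounded degree.

\begin{proof}[Proof of the claim]
Enlarge a branch of~$Y_j$ at~$x_j$ to a weakly optimal branch~$Y'$ of~$V_j$ with~$\delta(Y')\leq\delta(Y_j)$. Let~$T=\ws{Y'}\cap(x_j+G_j)$. Since~$\ws{Y'}$ is smooth, a branch of~$Y'\cap T$ containing that of~$Y_j$ has codimension at most~$\delta(Y')$ in the coset~$T$. It lies in~$X_j$. By weak optimality it is the branch of~$Y_j$, and~$T=\ws{Y_j}$. So~$G'_j=(G_{Y'}\cap G_j)^0$. This has bounded degree by Theorem~\ref{thm:gao}\eqref{it:fin} and B\'ezout's theorem.
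\end{proof}

If~$G'_j=G_j$ for all~$j$, then~$G_{X_j}=G_j$ and~$\sum\delta(X_j)\leq\sum\delta(Y_j)\leq\dim W$. This is the theorem.

Suppose instead that~$J=\{j\mid G'_j\neq G_j\}$ is not empty. For~$j\in J$, contract~$V_j$ along~$G'_j$ using Lemma~\ref{lem:vertical}. We get a generic sequence~$\bar x_j=q_j(x_j)$ in a variety~$\bar V_j$. As~$G_j$ is dominant, $|\bar x_j|\asymp|x_j|$. Apply the same lemma to~$\bar V_j$ and~$q_j(G_j)$. The component~$\bar X_j$ of~$\bar V_j\cap(\bar x_j+q_j(G_j))$ through~$\bar x_j$ has bounded degree and height~$o(|\bar x_j|^2)$.

After extraction, the maps~$\bigl((|x_j|/|\bar x_j|)\,q_j\bigr)_{j\in J}$ converge to a linear map~$\bar q$ on~$\C^{gr}$. Its kernel on~$\mathfrak g$ is~$H=\lim\bigoplus_j\Lie G'_j$, and~$\bar q(W)$ carries~$(\bar x_j)_{j\in J}$. Proposition~\ref{prop:carry} gives subvarieties~$\bar Y_j\subseteq\bar X_j$, not all points, such that
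\[
\dim(\bar q(W)\cap\bar H)\geq\sum_{j\in J}\delta(\bar Y_j),\qquad \bar H=\lim\bigoplus_{j\in J}\Lie G_{\bar Y_j}.
\]
Pull back a branch of~$\bar Y_j$ by the submersion~$(V_j,x_j)\to(\bar V_j,\bar x_j)$, and take the Zariski closure. We obtain~$Y_j^+$ with~$Y_j\subseteq Y_j^+\subseteq X_j$ and
\[
\dim Y_j^+\geq\dim Y_j+\dim\bar Y_j,\qquad\Lie G_{Y_j^+}=\Lie G'_j\oplus\Lie G_{\bar Y_j}.
\]
Put~$Y_j^+=Y_j$ for~$j\notin J$. The preimage of~$\bar H$ in~$\mathfrak g$ is~$H\oplus\bar H$, so
\[
\dim\bigl(W\cap(H\oplus\bar H)\bigr)=\dim(W\cap H)+\dim(\bar q(W)\cap\bar H)\geq\sum_j\delta(Y_j^+).
\]
This contradicts the maximality of~$\sum\dim Y_j$, and proves Theorem~\ref{thm:large}.

\section{Points of small height}\label{sec:small}

\begin{theorem}\label{thm:small}
Let~$x_n$ be a small generic sequence in~$V$, with~$\pi(x_n)\in\Sigma(A)$ and~$\dim V>0$. For large~$n$, there is a branch~$Y\subseteq V$ at~$x_n$ such that
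\[
\dim Y>0,\qquad\delta(Y)\leq\dim(B(x_n)\cap G_Y).
\]
\end{theorem}

\subsection{Arithmetic estimates}
Let~$A'$ be an abelian variety of bounded dimension over a number field~$F$, with stable Faltings height~$h_{\mathrm{Fal}}(A')$. Each of the following is bounded by a fixed polynomial in~$[F:\Q]\max\{1,h_{\mathrm{Fal}}(A')\}$. In (b)--(d), the variety~$A'$ is principally polarised.
\begin{enumerate}
\item[(a)] The least degree of an isogeny from~$A'$ to a given $F$-isogenous abelian variety~\cite{MW2,GR1}.
\item[(b)] The discriminant of~$\End(A')$ for the Rosati form~\cite{MW1,GR1}.
\item[(c)] The order of~$A'(F)_{\mathrm{tors}}$, and the inverse of the N\'eron--Tate height of a non-torsion point of~$A'(F)$~\cite{GR2}.
\item[(d)] The entries of a Siegel reduced period matrix of~$A'$~\cite{Au}.
\end{enumerate}
We also use the following results of Tsimerman~\cite{Ts}, which rest on the averaged Colmez formula. If~$A'$ is simple, with CM by a maximal order, then the discriminant of this order is polynomially bounded in~$[F:\Q]$. Moreover~$h_{\mathrm{Fal}}(A')$ is polynomially bounded in this discriminant.

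We may assume that~$A$ is principally polarised. Let~$K\ni\zeta_3$ be a number field over which~$V$, $A$, $P$ and~$\End(A)$ are defined. Let~$x\in A_s$ be a conjugate of~$x_n$ over~$K$, and put~$D=[K(x):K]$. Below, \emph{moderate} means bounded by a polynomial in~$D$ which does not depend on~$x$ or~$n$.

All endomorphisms of~$A_s\times A$ are defined over an extension of~$K(x)$ of bounded degree. Over this extension, $A_s$ is isogenous to a product of simple factors of~$A$, taken from a fixed finite list, and of simple CM abelian varieties with maximal orders. This product has moderate Faltings height by~\cite{Ts}. By~(a) and Faltings' estimates~\cite{Fa}, the heights~$h_{\mathrm{Fal}}(A_s)$ and~$h(s)$ are moderate. So is~$|x|^2$, since the sequence is small. In particular~$D\to\infty$ with~$n$, by Northcott's theorem.

The Rosati form is integral. So by~(b) and Minkowski's second theorem, $\End(A_s\times A)$ has a basis~$(\beta_i)$ of moderate norm. By~(c) and~\cite[Theorem~A]{Ma}, the relations among the points~$\beta_i(x,P)$ are generated by relations of moderate size. Hence the group of endomorphisms killing~$(x,P)$ has a basis~$(\alpha_i)$ of moderate norm. We pad both lists with zeros to a fixed length.

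Lift~$x$ to~$(v_x,\tau_x)$ in the set~$\mathcal F$, the product of~$[0,1)^{2g}$ with a suitable finite union of translates of Siegel's fundamental domain. The restriction of~$u$ to~$\mathcal F$ is definable in~$\R_{\mathrm{an},\exp}$~\cite{PS}. Fix a basis of~$H_1(A,\Z)$ and a lift~$v_P$ of~$P$. By~(d), the matrices of the~$\beta_i$ and~$\alpha_i$ on homology have moderate integer entries. So do the vectors~$k_i=\alpha_i(v_x,v_P)$.

\subsection{Proof of Theorem~\ref{thm:small}}
For a tuple~$y=(\beta_i,\alpha_i,k_i)$ of real matrices and vectors, let~$L_y$ be the set of~$(v,\tau)\in\cX_g$ such that
\[
J_\tau\oplus J_A\text{ commutes with all }\beta_i\text{ and }\alpha_i,\qquad\alpha_i(v,v_P)=k_i\text{ for all }i.
\]
Here~$J_A$ is the complex structure of~$A$. Let~$Z$ be the set of pairs~$(y,z)$ such that~$L_y$ lies above a single~$\tau$ and~$z\in L_y\cap\mathcal F\cap u^{-1}(V)$. This set is definable. For the tuple attached to~$x$ we have~$L_y=x+B(x)$, by Lemma~\ref{lem:rigid}. So the conjugates of~$x_n$ give~$D$ points of~$Z$, with distinct coordinates~$z$ and with moderate integral coordinates~$y$.

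We use the counting theorem~\cite[Corollary~7.2]{HP}, in the form~\cite[Theorem~9.1]{DR}. For~$\eps>0$ it provides a constant~$c$ with the following property. Suppose that a subset of~$Z$ has integral coordinates~$y$ of size at most~$T\geq1$, and more than~$cT^\eps$ distinct coordinates~$z$. Then~$Z$ contains a continuous definable path~$(y(t),z(t))$, $0\leq t\leq1$, which starts in this subset and is real analytic on~$(0,1)$, with~$y(t)$ semi-algebraic and~$z(t)$ non-constant.

For large~$n$ we thus get such a path, starting at the point attached to some conjugate~$x$ of~$x_n$. The Zariski closure of the~$u(z(t))$ is irreducible and of positive dimension. Let~$Y$ be a branch of it at~$x$ containing the beginning of the path, and write~$\ws Y$ as in~\eqref{eq:T}.

The set~$L_{y(t)}\cap\ws Y$ contains~$z(t)$. It is a complex affine subspace of one fibre of~$\cX_g\to\mathfrak H_g$, with direction
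\[
\{v\in U_\R\mid\alpha_i(t)(v,0)=0\text{ for all }i\}.
\]
At~$t=0$ its dimension is~$e=\dim(B(x)\cap G_Y)$. By semicontinuity, its dimension is at most~$e$ for small~$t>0$, and we may assume that it is constant there. These affine subspaces form a real semi-algebraic family of dimension at most one in a complex Grassmannian. Such a family lies on a complex algebraic curve. So the Zariski closure of their union has dimension at most~$e+1$.

Apply Theorem~\ref{thm:gao}\eqref{it:AS} to the complexification of the arc~$z(t)$ near a small~$t>0$. We get~$\delta(Y)\leq e$. Conjugating~$Y$ by an automorphism of~$\C$ over~$K$ which sends~$x$ to~$x_n$ proves Theorem~\ref{thm:small}.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:sharp}}\label{sec:proof}

We return to complex~$V$, $A$ and~$P$. Let~$K\subseteq\C$ be an algebraically closed field of finite transcendence degree over which they are defined. We may replace~$A$ by an isogenous principally polarised variety. We may also multiply it by elliptic curves, taking the new coordinates of~$P$ to be zero. This enlarges~$\Sigma(A)$ and changes no~$\Xi_{A'}$. Choosing the $j$-invariants suitably, we arrange that~$(A,P)$ defines a point~$a\in\cA_{g'}$ with~$\overline{\Q(a)}=K$.

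The dense sets in both theorems are countable unions of subvarieties defined over the countable field~$K$. So they contain a generic sequence~$x_n\in V(K)$. Put
\[
V_0=V\times\{a\}\subseteq\cA_g\times\cA_{g'}\subseteq\cA_{g+g'},\qquad x_{0,n}=(x_n,a).
\]
Then~$B(x_{0,n})=B(x_n)\times0$ and~$\ws{V_0}_P=\ws V_P\times\{a\}$. Hence~$\delta_P(V_0)=\delta_P(V)$.

We shall construct successive contractions~$(V_j,x_{j,n})$ in~$\cA_{g+g'}$. We omit~$n$, and write~$x_{j+1}=q_j(x_j)$ and~$B_j=B(x_j)$. By~\eqref{eq:B}, we have~$B_{j+1}=q_j(B_j)$.

\subsection{Descent to~\texorpdfstring{$\Qb$}{the algebraic numbers}}

\begin{proposition}\label{prop:descent}
There is a contraction~$(V_1,x_1)$ of~$(V_0,x_0)$ whose points~$x_1$ are defined over~$\Qb$, and which satisfies, for~$j=0$,
\begin{equation}\label{eq:absorb}
\delta_P(V_j)-\delta_P(V_{j+1})\leq\dim B_j-\dim B_{j+1}.
\end{equation}
\end{proposition}

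\begin{proof}
Let~$\mathcal T$, $\mathcal V$ and~$Y$ be the $\Qb$-Zariski closures of~$a$, $V_0$ and~$x_0$. Then $\dim Y=\dim\mathcal T$, and~$Y\to\mathcal T$ is \'etale at~$x_0$. Also~$V_0$ is a component of the fibre of~$\mathcal V$ over~$a$. For large~$n$ it is the only component through~$x_0$.

Enlarge the branch~$Y$ at~$x_0$ to a weakly optimal branch~$Y'$ of~$\mathcal V$ with $\delta(Y')\leq\delta(Y)$. By Theorem~\ref{thm:gao}\eqref{it:fin} we may assume that~$F=\ws{Y'}$ is a leaf of a fixed fibration. We contract~$V_0$ along this fibration. The branch~$Y$ determines a component of~$\iota^{-1}(Y)$ in~$\mathcal E$. It is defined over~$\Qb$, and the contracting morphism is constant on it, with value~$x_1$. So~$x_1$ is defined over~$\Qb$.

Both~$\ws Y$ and~$F$ project submersively onto~$\ws{\mathcal T}$. Denote their fibres over~$a$ by~$\ws Y^a$ and~$F^a$. We have~$\ws{V_0}_P\cap F\subseteq F^a$ and $\dim_{x_0}(V_0\cap F)\geq\dim Y'-\dim\mathcal T$. So~\eqref{eq:drop} gives
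\[
\delta_P(V_0)-\delta_P(V_1)\leq\delta(Y')-\delta(\mathcal T)\leq\delta(Y)-\delta(\mathcal T)=\dim\ws Y^a .
\]
The point~$x_0$ is generic in~$Y$ over~$\Qb$. So the endomorphisms of its abelian variety, and the relations which they impose on~$x_0$, persist along the branch~$Y$. They define a special subset of~$\cX_g\times\cX_{g'}$, which therefore contains~$\ws Y$. By Lemma~\ref{lem:rigid}, the fibre of this subset over~$a$ is~$x_0+B_0$. Thus $\dim\ws Y^a\leq\dim(B_0\cap G_F)$. Since~$q_0$ kills~$G_F$, we get~\eqref{eq:absorb}.
\end{proof}

All further contractions are defined over~$\Qb$. By Proposition~\ref{prop:contract}(3), their points lie above~$\Sigma(A)$ if we enlarge~$A$ at each step. Lemma~\ref{lem:alg} allows us to apply Theorems~\ref{thm:large} and~\ref{thm:small} to them.

\subsection{The tower}
Let~$j\geq1$, and suppose~$\dim V_j>0$. After extraction, the sequence~$x_j$ is small or large.

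If it is small, take~$Y$ from Theorem~\ref{thm:small}. Enlarging~$Y$ to a weakly optimal branch preserves the inequality~$\delta(Y)\leq\dim(B_j\cap G_Y)$. By Theorem~\ref{thm:gao}\eqref{it:fin}, we may then assume that~$\ws Y$ is a leaf of a fixed fibration. We contract along it. By~\eqref{eq:drop}, we have~$\delta_P(V_j)-\delta_P(V_{j+1})\leq\delta(Y)$. So~\eqref{eq:absorb} holds.

If it is large, choose a dominant~$G_j$ and contract along it, using Lemma~\ref{lem:vertical}. With~$X_j$ as in that lemma, \eqref{eq:drop} gives
\begin{equation}\label{eq:largestep}
\delta_P(V_j)-\delta_P(V_{j+1})\leq\dim G_j-\dim X_j.
\end{equation}

In both cases~$\dim V_{j+1}<\dim V_j$. So we reach a point~$V_k$, for which $\ws{V_k}_P=x_k+B_k$ and~$\delta_P(V_k)=\dim B_k$. Let~$J$ be the set of indices of the large steps.

By~\eqref{eq:c0}, the number~$h_j=h(\pi(x_j))+|x_j|^2$ is comparable to a Weil height of~$x_j$ on~$\cA_{g+g'}$. A contraction is a morphism on a finite cover, so~$h_{j+1}\ll h_j$ for~$j\geq1$. For~$j\in J$ we have~$h_{j+1}=o(|x_j|^2)$. Hence~$|x_{j'}|=o(|x_j|)$ whenever~$j<j'$ lie in~$J$, and Theorem~\ref{thm:large} applies to~$(x_j)_{j\in J}$. We fix a large~$n$ in the resulting subsequence.

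\subsection{Proof of Theorem~\ref{thm:main}}
Let~$C_j$ be the direction of~$\ws{V_j}_P$ at~$x_j$. Then
\[
B_j\subseteq C_j,\qquad C_{j+1}=q_j(C_j),\qquad C_0\subseteq A_{\pi(x_n)}\times0 .
\]
Put~$N_j=(C_j\cap\ker q_j)^0$ for~$j<k$, and~$N_k=C_k=B_k$. Then~$C_0$ is isogenous to~$\prod_jN_j$, and~$B_0$ is isogenous to~$\prod_j(B_j\cap N_j)^0$. For~$j\in J$ we have~$G_j=G_{X_j}\subseteq C_j$, so that~$N_j=G_j$.

Let~$p$ be the orthogonal projector onto~$\prod_{j\in J}G_j$, and put
\[
B'=\prod_{j\notin J}(B_j\cap N_j)^0\subseteq\prod_{j\notin J}N_j,\qquad
B''=p\bigl(B((x_j)_{j\in J})\bigr)\subseteq\prod_{j\in J}N_j .
\]
We add the inequalities~\eqref{eq:absorb} and~\eqref{eq:largestep} over all steps, and use Theorem~\ref{thm:large}. This gives
\begin{equation}\label{eq:final}
\delta_P(V)\leq\dim B'+\dim B''.
\end{equation}
Up to isogeny, $B'$ is a quotient of~$B_0$. So is~$B''$, by~\eqref{eq:B}. The product~$B'\times B''$ is isogenous to an abelian subvariety of~$C_0$. Hence there is a homomorphism~$B_0\times B_0\to A_{\pi(x_n)}$ whose image has dimension~$\dim B'+\dim B''$. Therefore
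\[
\delta_P(V)\leq w(B(x_n))\leq2\dim B(x_n).
\]
This proves Theorem~\ref{thm:main}.

For~$b=0$ we find that~$V=u(T)$, where~$T$ is as in~\eqref{eq:T} and is $P$-special. In the notation of~\S\ref{sec:ws} we have~$B(c)\subseteq G_T$. So~$dc\in\phi(P)+G_T$ for some~$d\geq1$ and~$\phi:A\to C$, and we may assume~$dv_0\in\Z^{2g}$. If~$V$ contains a torsion point, the same argument applies with~$0$ in place of~$P$. This proves Corollary~\ref{cor}.

\subsection{Proof of Theorem~\ref{thm:sharp}}
We now have~$\dim B_0\leq b$. By~\eqref{eq:final}, it suffices to show that~$B'=0$ or~$B''=0$.

Assume~\eqref{it:simple}. The variety~$C_0$, and the kernels on it of the composites~$q_j\cdots q_0$, define subspaces of~$\Q^{2g}$. These are sub-Hodge structures at every point of~$\ws V_P$. At a very general point of the germ of~$V$, the fibre is simple. So each of these subspaces is~$0$ or~$\Q^{2g}$, and at most one~$N_j$ is non-zero. Hence~$B'=0$ or~$B''=0$.

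Assume~\eqref{it:nd}. We show that~$J$ is empty. Otherwise let~$j=\min J$. The first~$j$ contractions compose to a submersion~$\ws{V_0}_P\to\ws{V_j}_P$, which restricts to a submersion of germs~$V_0\to V_j$. Let~$T$ be the preimage of~$x_j+G_j$ in~$\ws{V_0}_P$, and let~$Z$ be the preimage of~$X_j$ in~$V_0$. By~\eqref{eq:absorb},
\[
\codim_TZ=\delta(X_j)+\delta_P(V_0)-\delta_P(V_j)\leq\delta(X_j)+\dim B_0-\dim B_j .
\]
We have~$\delta(X_j)\leq\dim B''\leq\dim B_j$, so this codimension is at most~$b$. We also have~$\delta(X_j)<\dim G_j$, so it is less than
\[
\dim G_j+\dim C_0-\dim C_j=\dim G_T.
\]
As~$T$ is smooth, $Z\cap(x_0+G_T)$ has a branch of positive dimension whose codimension in~$x_0+G_T$ is at most~$b$. For large~$n$, this contradicts~\eqref{it:nd} and the genericity of~$x_n$. Theorem~\ref{thm:sharp} is proved.

\appendix

\section{A Liouville inequality for cycle classes}

The following result is used in~\S\ref{sec:vojta}, where~$I_Y(R)$ is defined. Its constants do not depend on the abelian varieties.

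\begin{theorem}\label{thm:liouville}
Given~$g,r\geq1$ and a rational~$\eps\in(0,1)$, there are integers $\theta,\omega\geq1$ with the following property. Let~$Y_j\subseteq A_{s_j}$ be irreducible subvarieties, for~$1\leq j\leq r$, and let~$Y=\prod Y_j$. Suppose that~$I_Y(R')>0$ for all~$R'$ at distance less than~$\eps$ from~$R$. Then
\[
I_Y(R)\geq\theta^{-1}\prod_j(\deg Y_j)^{-\omega}.
\]
\end{theorem}

\subsection{A semi-algebraic function}
We may fix the dimensions~$d_j$ of the~$Y_j$, and we put~$d=\sum d_j$. Choose coordinates~$z_1,\dots,z_g$ on~$\Lie A_{s_j}$ which are unitary for the principal polarisation. For~$\mu\in\{1,\dots,g\}^{d_j}$, let~$dz_\mu$ be the corresponding wedge product. The matrix
\[
T_j=\Bigl(i^{d_j^2}\int_{Y_j}dz_\mu\wedge d\bar z_\nu\Bigr)_{\mu,\nu}
\]
is a Hermitian endomorphism of~$(\C^g)^{\otimes d_j}$. Its entries are~$O(\deg Y_j)$, because the volume of~$Y_j$ is proportional to its degree. Let~$p$ be the orthogonal projector of~$\C^{gr}$ with kernel~$R$, and let~$\mathrm{Alt}$ be the antisymmetriser of~$(\C^{gr})^{\otimes d}$. Expanding~$\eta_R^d$ gives
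\[
I_Y(R)=\Psi(T,R):=\kappa\,\tr\bigl(p^{\otimes d}\circ\mathrm{Alt}\circ(T_1\otimes\dots\otimes T_r)\bigr),
\]
where~$\kappa>0$ is rational and depends only on the~$d_j$.

This formula defines a real number~$\Psi(T,R)$ for every tuple~$T$ of Hermitian matrices. Let~$\mathcal K(T)$ be the set of~$R$ such that~$\Psi(T,R')>0$ for all~$R'$ at distance less than~$\eps$ from~$R$. This set is compact. So
\[
F(T)=\min\bigl(\{1\}\cup\{\Psi(T,R)\mid R\in\mathcal K(T)\}\bigr)
\]
is positive. The function~$F$ is invariant under~$\mathrm U(g)^r$ and semi-algebraic over~$\Q$. We must bound it from below at the tuple attached to~$Y$.

\subsection{The invariants are algebraic numbers}
By the first fundamental theorem of invariant theory, the $\mathrm{GL}_g$-invariant polynomials in~$T_j$ are generated by finitely many functions
\begin{equation}\label{eq:inv}
\tr(\sigma\circ T_j^{\otimes k}),\qquad\sigma\in\mathfrak S_{kd_j}.
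\end{equation}
These separate the $\mathrm U(g)$-orbits of Hermitian matrices. Indeed, two disjoint compact orbits are separated by a polynomial, which we can average over~$\mathrm U(g)$.

We now evaluate them at the matrix attached to~$Y_j$. Let~$H=H^1(A_{s_j},\Z)$, with its unimodular alternating form~$\psi$. Define an endomorphism~$\Theta$ of the lattice~$H^{\otimes d_j}$ by
\[
\psi^{\otimes d_j}\bigl(\Theta(a_1\otimes\dots\otimes a_{d_j}),\,b_1\otimes\dots\otimes b_{d_j}\bigr)=\int_{Y_j}a_1\wedge\dots\wedge a_{d_j}\wedge b_1\wedge\dots\wedge b_{d_j}.
\]
The form~$\psi$ vanishes on~$H^{1,0}$ and on~$H^{0,1}$, and~$\psi(dz_l,d\bar z_m)=\pm2i\delta_{lm}$. So in the basis built from the~$dz_l$ and~$d\bar z_l$, the entries of~$\Theta$ are~$O(\deg Y_j)$. Only forms of type~$(d_j,d_j)$ have non-zero integral over~$Y_j$. Hence~$\Theta$ preserves~$(H^{1,0})^{\otimes d_j}$, and acts there by the transpose of~$T_j$, up to a fixed factor in~$\Q(i)^\times$.

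Up to a fixed factor, \eqref{eq:inv} is therefore a sum of some of the eigenvalues of the integer matrix~$\sigma^{-1}\circ\Theta^{\otimes k}$. This matrix has bounded size, and all its eigenvalues are~$O((\deg Y_j)^k)$. Let~$\xi$ be the tuple of real and imaginary parts of the numbers~\eqref{eq:inv}, for all~$j$. We conclude that~$\xi$ is algebraic, of bounded degree, and of logarithmic height~$O(1+\sum_j\log\deg Y_j)$.

\subsection{Proof of Theorem~\ref{thm:liouville}}
As the invariants separate orbits, we have~$F(T)=\bar F(\xi)$ for a function~$\bar F$ which is semi-algebraic over~$\Q$. The graph of~$\bar F$ is described by the signs of finitely many polynomials~$Q(\xi,t)$ with integer coefficients. For a given~$\xi$, one of them is non-zero as a polynomial in~$t$ and vanishes at~$t=\bar F(\xi)$. Otherwise all nearby values of~$t$ would also lie on the graph.

So~$F(T)$ is a non-zero algebraic number, of bounded degree and of height $O(1+\sum_j\log\deg Y_j)$. Liouville's inequality gives the required lower bound for~$F(T)$, and~$I_Y(R)\geq F(T)$.

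\section{On abelian varieties}

\subsection{Relations}

\begin{lemma}\label{lem:B}
Let~$x\in A'$, and let~$H$ be the Zariski closure of~$\Z\cdot(x,P)$ in~$A'\times A$. Let~$B(x)\times0$ be the neutral component of~$H\cap(A'\times0)$. Then~$B(x)$ is the smallest abelian subvariety~$B$ with~$x\in\Xi_{A'}+B$, and~\eqref{eq:B} holds.
\end{lemma}

\begin{proof}
If~$dx-\phi(P)\in B$, then the same relation holds on~$H$. So~$B(x)\subseteq B$. Conversely, the projection~$H^0/B(x)\to A$ has finite kernel. By Poincar\'e reducibility, a multiple of the other projection~$H^0/B(x)\to A'/B(x)$ comes from a homomorphism~$A\to A'$. Thus~$dx-\phi(P)\in B(x)$ for some~$d\geq1$ and some~$\phi$. As~$B(x)$ is divisible, $x\in\Xi_{A'}+B(x)$.

In~\eqref{eq:B}, the inclusion~$\subseteq$ follows from minimality. The other inclusion holds because~$(q\times1)(H)$ is the closure of~$\Z\cdot(q(x),P)$.
\end{proof}

\begin{lemma}\label{lem:rigid}
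Let~$x\in A_s$ with~$s\in\Sigma(A)$, and let~$(v_x,\tau_x)$ be a lift of~$x$. For~$(v,\tau)\in\cX_g$, the following are equivalent.
\begin{enumerate}
\item The structure~$J_\tau\oplus J_A$ commutes with~$\End(A_s\times A)$, and~$\alpha(v-v_x,0)=0$ for every endomorphism~$\alpha$ killing~$(x,P)$.
\item We have~$\tau=\tau_x$ and~$v-v_x\in\Lie B(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The common kernel of the~$\alpha$ contains the group~$H$ of Lemma~\ref{lem:B} with finite index. So the two conditions on~$v$ are equivalent. It remains to show that the commutation forces~$\tau=\tau_x$.

The structure~$J_\tau$ preserves each isotypic component of~$H_1(A_s,\R)$. On a component spanned by images of~$A$, it is determined by~$J_A$. Any other component has CM, so that~$J_{\tau_x}$ acts on it through~$\End(A_s)\otimes\R$ and commutes with~$J_\tau$. Two commuting complex structures which are positive for the same alternating form are equal, since otherwise they would be opposite on some non-zero vector.
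\end{proof}

\subsection{Hybrid orbits under contraction}

\begin{lemma}\label{lem:hybrid}
Fix a fibration and a CM point~$\tau_1^0\in\Omega_1$. Let~$\tau=(\tau_1,\tau_2)$ run through the points of~$\Omega$ above~$\Sigma(A)$, and put~$\tau^\flat=(\tau_1^0,\tau_2)$. Then the non-CM simple factors of the~$A_{\tau^\flat}$ lie in finitely many isogeny classes.
\end{lemma}

\begin{proof}
We take a finite set of such~$\tau$, and bound the number of classes in terms of~$g$ and~$\dim A$ alone. Let~$M$ be the Mumford--Tate group of the product of~$A$ with all these~$A_\tau$ and~$A_{\tau^\flat}$, and let~$\mathfrak m=\Lie M_\C$. Call an irreducible representation of~$\mathfrak m$ \emph{big} if its dimension exceeds one.

A simple factor has CM exactly when its homology has no big constituent. Non-isogenous simple factors have no constituent in common. So we must bound the number of big constituents of the~$H_1(A_{\tau^\flat},\C)$. We know that those of the~$H_1(A_\tau,\C)$ all occur in~$H_1(A,\C)$.

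Write~$\Lie\bG=\mathfrak g_1\oplus\mathfrak g_2$ as a sum of ideals, with~$\mathfrak g_1=\Lie\bG_1$. Accordingly, decompose~$\C^{2g}=\bigoplus_lE_l\otimes F_l$. The group~$M$ acts on~$H_1(A_\tau)$ through~$\bG$. A $\Q$-homomorphism from~$M$ is determined by its composite with the Hodge cocharacter. So the components~$\mathfrak m\to\mathfrak g_{1,\C}$ and~$\mathfrak m\to\mathfrak g_{2,\C}$ depend only on~$\tau_1$ and on~$\tau_2$ respectively. As $\mathfrak m$-modules,
\[
H_1(A_\tau,\C)=\bigoplus_lE_l(\tau_1)\otimes F_l(\tau_2),\qquad
H_1(A_{\tau^\flat},\C)=\bigoplus_lE_l(\tau_1^0)\otimes F_l(\tau_2).
\]
The~$E_l(\tau_1^0)$ are sums of characters, and do not depend on~$\tau$. It therefore suffices to bound the number of big constituents of the~$F_l(\tau_2)$.

Describe such a constituent by its highest weight~$\lambda\neq0$ for~$[\mathfrak m,\mathfrak m]$ and its central character~$\chi$. For every constituent~$(\lambda',\chi')$ of~$E_l(\tau_1)$, the representation~$(\lambda+\lambda',\chi+\chi')$ is big and occurs in~$H_1(A_\tau,\C)$. Hence it occurs in~$H_1(A,\C)$.

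Let~$n_i$ be the coordinates of~$\lambda+\lambda'$ on the fundamental weights. For a given~$\lambda+\lambda'$ there are at most~$\prod(n_i+1)$ choices of~$\lambda$, and this is at most~$2\dim A$ by Weyl's dimension formula. Finally, $\mathfrak m$ acts on~$E_l(\tau_1)$ with trace zero, because~$\mathfrak g_1$ is semisimple. So~$\chi$ is the mean of the~$\chi+\chi'$, counted with multiplicity. It is thus the mean of at most~$2g$ central characters of~$H_1(A,\C)$, which leaves boundedly many choices.
\end{proof}

\subsection{Algebraic points}

\begin{lemma}\label{lem:alg}
For~$(A,P)$ over~$\C$ there is a pair~$(A_1,P_1)$ over~$\Qb$ with the following properties. The algebraic points of~$\Sigma(A)$ lie in~$\Sigma(A_1)$. For every abelian variety~$A'$ over~$\Qb$ and every~$x\in A'(\Qb)$, the two pairs define the same~$B(x)$.
\end{lemma}

\begin{proof}
Let~$A_2$ be a product of $\Qb$-models of those simple factors of~$A$ which have one. The group~$\Xi_{A_2}\cap A_2(\Qb)$ has finite rank. Choose~$k\geq1$ and $P_1\in A_1=A_2^k$ whose coordinates lie in this group and span it over~$\Q$.

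For~$A'$ over~$\Qb$, the subgroup of~$A'$ attached to~$(A_1,P_1)$ is then~$\Xi_{A'}\cap A'(\Qb)$. Indeed, both groups are compatible with products and isogenies, so we may take~$A'$ simple. If~$A'$ is a factor of~$A_2$, the equality holds by construction. Otherwise both groups are the torsion subgroup.

By~\eqref{eq:B}, we have~$B(x)\subseteq B$ exactly when the image of~$x$ in~$A'/B$ lies in~$\Xi_{A'/B}$. Every abelian subvariety~$B\leq A'$ is defined over~$\Qb$, and the lemma follows.
\end{proof}

\end{document}
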